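\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\title{The Kung--Traub conjecture holds,\\ even with arbitrary linear information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\citet{KT74} constructed iterations that converge to a simple zero of a scalar function with order $2^{n-1}$, using $n$ evaluations of the function or its derivatives per step. They conjectured that no iteration without memory does better. This was known for $n\le 3$, and for larger $n$ under restrictions on which derivatives are evaluated where. We prove the conjecture for every $n$. The bound holds even if each evaluation is an arbitrary continuous linear functional, chosen adaptively, and it holds for zeros of any multiplicity. We also determine the optimal order when evaluations are made in parallel rounds. Unlimited memory cannot raise the order per evaluation above $2$, and randomization does not help, already on random polynomials of degree $n$. The proof uses a resisting oracle resembling that of \citet{CB22}: it perturbs a monomial by a sum of polynomial bumps, each invisible to all earlier queries.
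\end{abstract}

\section{Introduction}

This paper concerns the scalar equation
\begin{equation}\tag{P}
f(t)=0,
\end{equation}
where $f$ is real analytic near a simple zero $\alpha$. Such equations are solved inside many larger computations, including line searches, trust-region subproblems and shooting methods. Their cost is usually dominated by the evaluations of $f$ and its derivatives. The basic task is therefore the following.
\begin{quote}
\emph{Given a point $x$ near $\alpha$, make $n$ evaluations of $f$ or of its derivatives, each chosen in light of the previous answers, and return a point as close to $\alpha$ as possible.}
\end{quote}
A procedure for this task, applied repeatedly, is called a multipoint iteration without memory. It has order at least $p$ if the error of its output is $O(|x-\alpha|^p)$. Newton's method has order $2$ with two evaluations. The methods of \citet{Ost60} and \citet{Jar66} have order $4$ with three. \citet{KT74} reached order $2^{n-1}$ for every $n$, which raises a question:
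\begin{quote}
\emph{Can an iteration without memory have order greater than $2^{n-1}$ with $n$ evaluations per step?}
\end{quote}
Kung and Traub conjectured that it cannot. Their conjecture became the benchmark of the subject, and methods of order $2^{n-1}$ are customarily called optimal on the strength of it \citep{PNPD13}. To the best of our knowledge it has remained open for every $n\ge4$. We prove that \emph{the conjecture is true for all $n$}.

Our approach has a parallel in a different area. \citet{CB22}, building on \citet{HM21}, showed that gradient descent cannot be accelerated on hyperbolic spaces, even when the oracle is exact. Their adversary holds many well-separated candidate solutions. After seeing a query, it retains candidates far from that query, and it adds bump functions that leave all previous answers unchanged. We use a similar scheme for analytic functions and for queries that need not be attached to any point.

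The argument gives more than the conjecture asks for. Evaluations may be arbitrary continuous linear functionals, such as integrals or divided differences, and the zero may be multiple. The same tools also handle parallel evaluations, methods with memory and randomized methods.

\subsection{Key ideas: building hard analytic functions}

Suppose first that the method has only evaluated $f$ itself, at points $z_1,\dots,z_k$. The polynomial
\begin{equation}\label{eq:classical}
g(t)=\prod_{j=1}^k\frac{t-z_j}{a-z_j}
\end{equation}
is invisible to these queries and equals $1$ at $a$. Its size is about $1/\prod_j|a-z_j|$. Adding a multiple of $g$ of bounded size moves a zero near $a$ by about $\prod_j|a-z_j|$. This classical observation leads to the exponent $2^{n-1}$.

It fails for general queries. Jarratt's method evaluates $f(x)$, $f'(x)$ and $f'(y)$, with $y=x-\frac23f(x)/f'(x)$. The cubic invisible to these queries is $(t-x)^2(t-w)$, where $w=x-f(x)/f'(x)$. Thus the query at $y$ acts like a query at $w$, which is much closer to $\alpha$. The difficulty of the conjecture is to rule out larger gains from many such coincidences.

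We do not classify the coincidences. We show that every linear query has a finite set of \emph{virtual points}, determined by that query and the earlier ones, and that a bump as small as \eqref{eq:classical} exists at every point far from these sets (Lemma~\ref{lem:bump}). This lemma plays a role like that of compact support in the construction of \citet{CB22}. The oracle then uses a packing, as theirs does. It lays out more candidate zeros than there are virtual points, picks one that the new query has missed, and moves the zero there before answering.

\subsection{Algorithm and problem classes}\label{sec:classes}

Let $\calE$ be the space of entire functions that are real on $\R$, with the topology of uniform convergence on compact sets. Write $\|f\|_R=\max\{|f(t)|:t\in\C,\ |t|\le R\}$. An \emph{evaluation} is a continuous linear functional $\ell\colon\calE\to\R$. The main example is $f\mapsto f^{(j)}(z)$, with $j\ge0$ and $z\in\R$.

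\begin{definition}\label{def:class}
For an integer $\mu\ge1$, the class $\calF_\mu$ consists of all $f\in\calE$ such that
\begin{itemize}[nosep]
\item $\|f-t^\mu\|_2\le\frac12$, and
\item $f(\alpha)=\dots=f^{(\mu-1)}(\alpha)=0$ for some $\alpha=\alpha(f)\in(-1,1)$.
\end{itemize}
\end{definition}
The zero $\alpha$ has multiplicity exactly $\mu$, and it is the only zero of $f$ in $[-1,1]$ (Section~\ref{sec:norms}). The conjecture concerns $\mu=1$.

A \emph{method without memory} $\varphi$ with $n$ evaluations receives a point $x\in\R$. It chooses each evaluation as a function of $x$ and of the previous answers. Finally it returns a number $\varphi_f(x)$, which is a function of $x$ and of all $n$ answers. These functions are arbitrary and need not even be measurable. A method that is only partially defined can be extended in any way.

The method has \emph{order at least $p$ on $\calF_\mu$} if $\varphi_f(x)-\alpha=O(|x-\alpha|^p)$ as $x\to\alpha$, for every $f\in\calF_\mu$. The constant may depend on $f$. An iteration of order $p$ in the sense of \citet{KT74} has order at least $p$ on $\calF_1$, because the functions in $\calF_1$ are analytic with nonvanishing derivative on $(-1,1)$.

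A \emph{method with memory of width $q$} runs forever from fixed initial data. In round $s=1,2,\dots$ it chooses $q$ evaluations, as an arbitrary function of all answers from earlier rounds. It then sees their values and outputs an approximation $y_s$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $n,\mu\ge1$, and let $\varphi$ be a method without memory with $n$ evaluations. There are a function $f\in\calF_\mu$ and points $x_j\to\alpha$, with $x_j\neq\alpha$, such that
\[
|\varphi_f(x_j)-\alpha|\ \ge\ |x_j-\alpha|^{\,2^{n-1}+1/j}\qquad\text{for all } j\ge1.
\]
In particular, $\varphi$ does not have order greater than $2^{n-1}$.
\end{theorem}

The first part of the next corollary was conjectured by \citet{Woz76}. The second part contains the analogue of the Kung--Traub conjecture for systems proposed by \citet{ACT11}.

\begin{corollary}\label{cor:variants}
Consider methods without memory that make $n$ evaluations per step.
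\begin{enumerate}[label=(\alph*),nosep]
\item For every $m\ge0$, the largest order attainable for simple zeros of $f^{(m)}$, using evaluations of $f$ and its derivatives, is $2^{n-1}$. The case $m=1$ covers nondegenerate minimizers.
\item For nonsingular zeros of analytic maps $F\colon\R^d\to\R^d$, the order is at most $2^{n-1}$, even if one evaluation returns $F(z)$ or an entire derivative $D^jF(z)$.
\end{enumerate}
\end{corollary}

Memory removes the loss of one evaluation per step, and it gives nothing more.

\begin{theorem}\label{thm:memory}
Let $q,\mu\ge1$. For every countable family of methods with memory of width $q$, there is a single $f\in\calF_\mu$ on which each of them satisfies
\[
|y_s-\alpha|\ \ge\ \exp\big(-s^3(q+1)^s\big)\qquad\text{for infinitely many } s.
\]
\end{theorem}

The family can be one iteration started from all rational initial data, so the theorem applies to iterations that converge only locally. Taking $q=1$ shows that an iteration with memory which makes $n$ new evaluations per step has order at most $2^n$. Equivalently, its efficiency index is at most $2$.

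Finally, hard functions are not rare. Let $\calB\subset\calF_1$ be the set of real polynomials $f$ of degree at most $n$ with $\|f-t\|_2\le\frac14$.

\begin{theorem}\label{thm:random}
Let $0<\eps\le\frac14$. Draw $f$ uniformly from $\calB$, and then $x$ uniformly from $[\alpha-\eps,\alpha+\eps]$. Every measurable, possibly randomized method without memory with $n$ evaluations satisfies
\[
\Pr\Big[\,|\varphi_f(x)-\alpha|<(\tau^2\eps)^{2^{n-1}}\Big]\ \le\ C_n\tau\qquad\text{for all }0<\tau\le\tfrac12,
\]
where $C_n$ depends only on $n$.
\end{theorem}

The degree cannot be lowered, since $n$ evaluations determine a polynomial of degree $n-1$. We leave open the exact optimal order for systems, where the bound in Corollary~\ref{cor:variants}(b) need not be attained.

\subsection{Comparison to literature: best known bounds on the order}

The conjecture was proved for $n=2$ by \citet{KT76} and for $n=3$ by \citet{Mee76}. \citet{Woz76} proved it for \emph{Hermite information}, in which a method that evaluates $f^{(j)}(z)$ must also evaluate $f(z),\dots,f^{(j-1)}(z)$. \citet{Was81} extended it to a wider class of iterations, including those whose associated complex Birkhoff interpolation problem is poised. Theorem~\ref{thm:main} needs no such hypothesis.

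For methods with memory, \citet{BWW73} showed that the order is at most $q+1$ when each step evaluates $f,\dots,f^{(q-1)}$ at one point, and that this bound is best possible. Theorem~\ref{thm:memory} gives the same bound for $q$ arbitrary evaluations. Appendix~\ref{app:lit} discusses further work and the origins of our tools.

\section{Preliminaries and the packing property}

\subsection{Cauchy estimates}\label{sec:norms}

For $g\in\calE$, $a\in[-1,1]$, $R\ge2$ and $i\ge0$, Cauchy's inequality on the unit disk around $a$ gives
\begin{equation}\label{eq:cauchy}
|g^{(i)}(a)|/i!\ \le\ \|g\|_R.
\end{equation}
Hence every $f\in\calF_\mu$ satisfies $\frac12\le f^{(\mu)}/\mu!\le\frac32$ on $[-1,1]$. By Taylor's theorem, $\alpha(f)$ then has multiplicity exactly $\mu$ and is the only zero of $f$ in that interval.

\subsection{The packing property}

The distance to the empty set is taken to be $+\infty$.

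\begin{lemma}[Packing]\label{lem:packing}
Let $Y\subset\C$ have at most $m$ points, where $m\ge1$. Every real interval $[a-r,a+r]$ with $r>0$ contains a point $b$ such that $\dist(b,Y)\ge r/m$.
\end{lemma}
\begin{proof}
Place $m+1$ candidates in the interval, with spacing $2r/m$. The open disks of radius $r/m$ around them are disjoint, so one of these disks contains no point of $Y$.
\end{proof}

\subsection{Virtual points and bump polynomials}

The next lemma generalizes \eqref{eq:classical} to arbitrary evaluations. Its parameter $N$ is a \emph{horizon}, which bounds the degrees of the polynomials we use. Set
\[
\Gamma(N,R)=(R+2)^N8^{N^2}.
\]

\begin{lemma}[Bump polynomials]\label{lem:bump}
Let $N\ge1$. To every list of evaluations $\ell_1,\dots,\ell_k$ with $0\le k\le N$ one can assign finite sets $Z_1^N,\dots,Z_k^N\subset\C$, called virtual points, with the following properties. The set $Z_j^N$ depends only on $N$ and $\ell_1,\dots,\ell_j$. Together the sets have at most $8^N$ points. Moreover, suppose that $b\in[-1,1]$ and $1\ge\delta_1\ge\dots\ge\delta_k>0$ satisfy
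\begin{equation}\label{eq:far}
\dist(b,Z_j^N)\ge\delta_j\qquad\text{for } j=1,\dots,k.
\end{equation}
Then for each $0\le i\le N-k$ there is a real polynomial $g_i$ of degree at most $k+i$ such that:
\begin{enumerate}[label=\textbf{BP\arabic*},nosep,leftmargin=3.5em]
\item\label{BP1} $\ell_1(g_i)=\dots=\ell_k(g_i)=0$;
\item\label{BP2} $g_i(t)=(t-b)^i+O\big((t-b)^{i+1}\big)$ as $t\to b$;
\item\label{BP3} $\|g_i\|_R\le\Gamma(N,R)/(\delta_1\cdots\delta_k)$ for all $R\ge2$.
\end{enumerate}
\end{lemma}

Two features matter. The virtual points of a query do not depend on later queries. Also, each $\delta_j$ appears in \ref{BP3} to the first power only, however many virtual points there are. The bumps allow us to move a zero without being noticed.

\begin{lemma}[Moving the zero]\label{lem:move}
In the setting of Lemma~\ref{lem:bump}, assume \eqref{eq:far} and $k+\mu\le N$. Let $R\ge2$ and $B=\Gamma(N,R)/(\delta_1\cdots\delta_k)$. Let $f\in\calF_\mu$ have its zero at $a$, where $|b-a|\le1/B$. Then there is a real polynomial $H$ such that $f+H$ vanishes to order at least $\mu$ at $b$,
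\[
\ell_1(H)=\dots=\ell_k(H)=0,\qquad\text{and}\qquad \|H\|_R\le8^\mu B\,|b-a|.
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:bump}.

\section{Technical version of the main theorem and proof of the key lemma}

It costs nothing to let the method make several evaluations at once. A method without memory has \emph{schedule} $\kk=(k_1,\dots,k_s)$, with all $k_i\ge1$, if it works in $s$ rounds and chooses the $k_i$ evaluations of round $i$ using only $x$ and the answers from earlier rounds. Put
\[
n=k_1+\dots+k_s,\qquad P(\kk)=k_1(k_2+1)(k_3+1)\cdots(k_s+1).
\]

\begin{theorem}\label{thm:tech}
Let $\mu\ge1$, and let $\varphi$ be a method without memory with schedule $\kk$. There are $f\in\calF_\mu$ and points $x_j\to\alpha$, with $x_j\ne\alpha$, such that
\[
|\varphi_f(x_j)-\alpha|\ge|x_j-\alpha|^{P(\kk)+1/j}\qquad\text{for all }j\ge1.
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $\kk=(1,\dots,1)$. Hermite interpolation attains order $P(\kk)$ (Appendix~\ref{app:match}), so $P(\kk)$ is the optimal order for every schedule.

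\subsection{Key lemma: defeating one run}

One function $f$ must be hard for infinitely many starting points. We therefore build $f$ in stages, and each stage defeats one run of the method. Since the method may be discontinuous, later stages must preserve all earlier answers exactly. The following notion records what the oracle has committed to.

\begin{definition}
A \emph{position} is a pair $(f,\Lambda)$, where $f\in\calF_\mu$ satisfies $\|f-t^\mu\|_2<\frac12$, and $\Lambda=(\ell_1,\dots,\ell_{k_0})$ is a possibly empty list of evaluations with $\alpha(f)\notin Z_j^{k_0+\mu}$ for all $j\le k_0$.
\end{definition}

The last condition ensures that the zero can still be moved.

\begin{lemma}\label{lem:key}
Let $(f,\Lambda)$ be a position, and let $R\ge2$ and $\eta>0$. There is a constant $c\in(0,1)$, depending only on $\mu,f,\Lambda,R,\eta$, with the following property. For every method $\varphi$ without memory, with any schedule $\kk$ and $n$ evaluations, and for every $\eps\in(0,1]$, there are a position $(\tilde f,\tilde\Lambda)$ and a point $x\in\R$ such that:
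\begin{enumerate}[label=\textbf{L\arabic*},nosep,leftmargin=3em]
\item\label{L1} $\|\tilde f-f\|_R\le\eta$ and $|\alpha(\tilde f)-\alpha(f)|\le\eta$;
\item\label{L2} $\ell(\tilde f)=\ell(f)$ for every $\ell$ in $\Lambda$;
\item\label{L3} $\tilde\Lambda$ is $\Lambda$ followed by the $n$ evaluations that $\varphi$ makes on $\tilde f$ when started at $x$;
\item\label{L4} $\frac12\eps\le|x-\alpha(\tilde f)|\le\frac32\eps$;
\item\label{L5} $|\varphi_{\tilde f}(x)-\alpha(\tilde f)|\ge(c^{n^2}\eps)^{P(\kk)}$.
\end{enumerate}
\end{lemma}

Start from the position $(f_0,\Lambda_0)$ with $f_0=t^\mu$ and $\Lambda_0$ empty, and apply Lemma~\ref{lem:key} repeatedly. Stage $j\ge1$ uses the position $(f_{j-1},\Lambda_{j-1})$, the radius $R=j+1$ and a tolerance $\eta_j$, where $\eta_1=\frac18$. These data determine a constant $c_j$. Knowing $c_j$, we may choose any method $\varphi^j$ and any $\eps_j\in(0,1]$. The lemma returns $(f_j,\Lambda_j)$ and $x_j$. Let $\Delta_j$ denote the right-hand side of \ref{L5} at this stage, and set
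\[
\eta_{j+1}=\min\{\eta_j/2,\ \eps_j/8,\ \Delta_j/4\}.
\]

\begin{lemma}[Passing to the limit]\label{lem:limit}
The functions $f_j$ converge in $\calE$ to some $f\in\calF_\mu$. Its zero $\alpha$ satisfies, for every $j$,
\[
\tfrac14\eps_j\le|x_j-\alpha|\le2\eps_j\qquad\text{and}\qquad|\varphi^j_f(x_j)-\alpha|\ge\tfrac12\Delta_j.
\]
\end{lemma}
\begin{proof}
The tolerances sum to at most $\frac14$, and the radii tend to infinity. By \ref{L1}, the $f_j$ converge uniformly on compact sets to some $f\in\calE$ with $\|f-t^\mu\|_2\le\frac14$, and $\alpha(f_j)$ converges to some $\alpha\in[-\frac14,\frac14]$. Derivatives also converge uniformly on compact sets. So $f$ vanishes to order at least $\mu$ at $\alpha$, and $f\in\calF_\mu$.

By \ref{L2}, \ref{L3} and the continuity of evaluations, $\ell(f)=\ell(f_j)$ for every $\ell$ in $\Lambda_j$. Started at $x_j$, the method $\varphi^j$ therefore makes the same evaluations and receives the same answers on $f$ as on $f_j$. Thus $\varphi^j_f(x_j)=\varphi^j_{f_j}(x_j)$. Finally,
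\[
|\alpha-\alpha(f_j)|\le2\eta_{j+1}\le\min\{\eps_j/4,\ \Delta_j/2\}.
\]
Combine this with \ref{L4} and \ref{L5}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Use $\varphi^j=\varphi$ at every stage, and write $P=P(\kk)$. Once $c_j$ is known, choose $\eps_j\le1/j$ so small that
\[
\tfrac12(c_j^{n^2}\eps_j)^P\ge(2\eps_j)^{P+1/j}.
\]
Lemma~\ref{lem:limit} gives $0<|x_j-\alpha|\le2/j$ and $|\varphi_f(x_j)-\alpha|\ge(2\eps_j)^{P+1/j}\ge|x_j-\alpha|^{P+1/j}$.
\end{proof}

\subsection{Proof of the key lemma~\ref{lem:key}}

Write $a=\alpha(f)$, and let $k_0$ be the length of $\Lambda$. Decreasing $\eta$ if necessary, assume
\begin{equation}\label{eq:eta}
\eta<\min\big\{1-|a|,\ \tfrac12-\|f-t^\mu\|_2\big\}.
\end{equation}
Fix the horizon $N=k_0+n+\mu$ and put $\Gamma=\Gamma(N,R)$. We treat $\Lambda$ as round $0$ and the output of the method as round $s+1$. For $0\le i\le s$, let $Y_i$ be the union of the sets $Z_j^N$ belonging to the evaluations of round $i$. Let $Y_{s+1}$ consist of the output alone. Each $Y_i$ has at most $8^N$ points, and it is determined before round $i$ is answered.

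In round $i$ the oracle moves the zero by at most $r_i$, to a point $a_i$ at distance at least $2\rho_i$ from $Y_i$. The two scales are related by
\[
r_i=2\cdot8^N\rho_i,
\]
so Lemma~\ref{lem:packing} always supplies such a point. Within this proof, $f_i$ denotes the function held by the oracle after round $i$.

\medskip\noindent\textbf{Base case: round $0$.}
The horizon has grown from $k_0+\mu$ to $N$, so $a$ may now be a virtual point of $\Lambda$. We use the old horizon to move away from $Y_0$. Since $(f,\Lambda)$ is a position, there is $\gamma\in(0,1]$ with $\dist(a,Z_j^{k_0+\mu})\ge2\gamma$ for all $j\le k_0$. Put
\[
B_0=\Gamma(k_0+\mu,R)\,\gamma^{-k_0},\qquad r_0=\min\Big\{\gamma,\ \frac{\eta}{2\cdot8^\mu B_0}\Big\}.
\]
The number $r_0$ does not depend on $\varphi$, $n$ or $\eps$. Choose $a_0$ with $|a_0-a|\le r_0$ and $\dist(a_0,Y_0)\ge2\rho_0$. This point is at distance at least $\gamma$ from each $Z_j^{k_0+\mu}$. Apply Lemma~\ref{lem:move} with horizon $k_0+\mu$ and all $\delta_j=\gamma$. It gives $f_0$, which agrees with $f$ on $\Lambda$, vanishes to order at least $\mu$ at $a_0$, and satisfies $\|f_0-f\|_R\le\eta/2$. By \eqref{eq:eta}, $f_0\in\calF_\mu$.

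We start the method at $x=a_0+\eps$.

\medskip\noindent\textbf{The remaining scales.}
Define
\begin{equation}\label{eq:rho}
\tau=\frac{\eta\,\rho_0^{k_0+1}}{8^{\mu+2N}\,\Gamma},\qquad\rho_1=\tau\eps,\qquad\rho_i=\tau\prod_{h=1}^{i-1}\rho_h^{k_h}\quad(2\le i\le s+1).
\end{equation}
Then $2\cdot8^N\tau\le\rho_0/4\le\frac14$. It follows that $r_1\le\eps/4$, and that $r_{i+1}\le\rho_i/2\le r_i/2$ for $0\le i\le s$. Therefore
\begin{equation}\label{eq:tails}
\sum_{h>i}r_h\le\rho_i\quad(0\le i\le s),\qquad\sum_{h\ge1}r_h\le\frac\eps2,\qquad\sum_{h\ge0}r_h\le2r_0\le\eta.
\end{equation}
For $1\le i\le s+1$, put $B_i=\Gamma\prod_{h=0}^{i-1}\rho_h^{-k_h}$. By \eqref{eq:rho},
\begin{equation}\label{eq:cost}
B_ir_i\le2\cdot8^N\tau\,\Gamma\rho_0^{-k_0}\le2\eta\,8^{-\mu-N}\le1.
\end{equation}

\medskip\noindent\textbf{Inductive step.}
We show that after round $i$ the oracle holds $f_i\in\calF_\mu$, with zero $a_i$, such that:
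\begin{enumerate}[label=\textbf{IH\arabic*},nosep,leftmargin=3.5em]
\item\label{IH1} $\|f_i-f\|_R\le\eta/2+2i\,8^{-N}\eta$;
\item\label{IH2} $f_i$ agrees with $f$ on $\Lambda$ and is consistent with every answer given so far;
\item\label{IH3} $\dist(a_h,Y_h)\ge2\rho_h$ for $0\le h\le i$, and $|a_h-a_{h-1}|\le r_h$ for $1\le h\le i$.
\end{enumerate}
These properties hold for $i=0$. Let $1\le i\le s+1$, and assume them for $i-1$. The method announces the evaluations of round $i$, or its output if $i=s+1$. This determines $Y_i$. Choose $a_i$ with $|a_i-a_{i-1}|\le r_i$ and $\dist(a_i,Y_i)\ge2\rho_i$. This gives \ref{IH3}. By \eqref{eq:eta} and \eqref{eq:tails}, we have $a_i\in(-1,1)$ and
\begin{equation}\label{eq:stillfar}
\dist(a_i,Y_h)\ge2\rho_h-\rho_h=\rho_h\qquad\text{for all }h<i.
\end{equation}

Apply Lemma~\ref{lem:move}, with horizon $N$, to the function $f_{i-1}$, the point $b=a_i$, and the list of evaluations from rounds $0,\dots,i-1$. Take $\delta_j=\rho_h$ when $\ell_j$ belongs to round $h$. These numbers are nonincreasing. Condition \eqref{eq:far} is \eqref{eq:stillfar}, the constant $B$ equals $B_i$, and $|a_i-a_{i-1}|\le1/B_i$ by \eqref{eq:cost}. We obtain a polynomial $H$, invisible to all earlier rounds, with
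\[
\|H\|_R\le8^\mu B_ir_i\le2\cdot8^{-N}\eta.
\]
Set $f_i=f_{i-1}+H$. If $i\le s$, answer the evaluations of round $i$ according to $f_i$. Then \ref{IH1} and \ref{IH2} hold. Since $i\le N$, \ref{IH1} implies $\|f_i-f\|_R\le\eta$. So $f_i\in\calF_\mu$ by \eqref{eq:eta}, and its zero is $a_i$.

\medskip\noindent\textbf{Conclusion.}
Let $\tilde f=f_{s+1}$, and let $\tilde\Lambda$ list the evaluations of rounds $0,\dots,s$. This list has length $N-\mu$. By \eqref{eq:eta} and \eqref{eq:stillfar}, the pair $(\tilde f,\tilde\Lambda)$ is a position. Properties \ref{L2} and \ref{L3} follow from \ref{IH2}. Properties \ref{L1} and \ref{L4} follow from \ref{IH1} and \eqref{eq:tails}.

By \ref{IH3}, the output is at distance at least $\rho_{s+1}$ from the zero of $\tilde f$. Definition \eqref{eq:rho} gives $\rho_2=\tau(\tau\eps)^{k_1}\ge(\tau^2\eps)^{k_1}$, and $\rho_{i+1}=\rho_i^{k_i+1}$ for $i\ge2$. Hence
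\begin{equation}\label{eq:final}
\rho_{s+1}\ge(\tau^2\eps)^{P(\kk)}.
\end{equation}
The formulas for $\rho_0$, $\Gamma$ and $\tau$ show that $\log(1/\tau)\le CN^2$, where $C$ depends only on $\mu,k_0,r_0,R,\eta$. Since $N\le(k_0+\mu+1)n$, we have $\tau^2\ge c^{n^2}$ for some $c\in(0,1)$ depending only on the same quantities. This proves \ref{L5}. \qed

\appendix

\section{Further literature review}\label{app:lit}

Information that is not of Hermite type can be very effective. \citet{Bre76} extended Jarratt's idea to methods that use many derivative evaluations, and \citet{Kac76} raised the order by evaluating an integral. Our theorems cover both kinds of method. \citet{Bab16} exceeded the Kung--Traub bound on quadratic equations. That is consistent with Theorem~\ref{thm:random}, since three evaluations determine a quadratic.

\citet{Sik82} proved that bisection is optimal against adaptive linear information. His bound is a worst case over smooth functions that change sign, and it does not address the local order at a zero of an analytic function. \citet{NRW95} studied the average cost of zero finding under Gaussian measures on functions of finite smoothness.

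Several of our tools are classical. Perturbations of the form \eqref{eq:classical} underlie the bounds of \citet{BWW73}, \citet{KT74} and \citet{Woz76}. Building one hard function as a series of perturbations, each in the kernel of the earlier information, is the approach of Trojan to the asymptotic setting \citep[Ch.~10]{TWW88}. Conditioning a Gaussian measure on adaptive linear information is also standard \citep{TWW88}. The elimination step \eqref{eq:darboux} below is a Darboux transformation \citep{Cru55}, closely related to the factorization of differential operators by Wronskians \citep{Pol22}. We apply it in the variable that represents the candidate zero.

From \citet{CB22} we take the use of a packing of candidates, with a choice among them made after each query. Their oracle also has bumps whose admissible size is set by the distance to past queries. Their lower bounds for geodesically convex optimization have since been sharpened \citep{CB23,Cri26,Wu26}. Those works do not concern orders of root-finding iterations.

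\section{Bump polynomials}\label{app:bump}

\subsection{Proof of Lemma~\ref{lem:bump}}

\paragraph{Construction.}
Fix an integer $M$ with $0\le M\le N$. We define real polynomials $K_j(t,a)$ in two variables, and nonzero real polynomials $L_j(a)$, for $j\le\min\{k,M\}$. Start from
\[
K_0(t,a)=(t-a)^M.
\]
An evaluation acts on the variable $t$, coefficient by coefficient in $a$. Given $K_{j-1}$, let $L_j(a)=\ell_j(K_{j-1}(\cdot,a))$ if this polynomial is not identically zero, and let $L_j=1$ otherwise. Then set
\begin{equation}\label{eq:darboux}
K_j=L_j\,\partial_aK_{j-1}-L_j'\,K_{j-1}.
\end{equation}
The degree of $K_j$ in $t$ is at most $M$. Its degree in $a$ at most doubles at each step, so it is at most $2^jM$. Consequently $\deg L_j\le2^{j-1}M$.

Define $Z_j^N$ as the set of all complex roots of the polynomials $L_j$ obtained for $M=j,\dots,N$. It depends only on $N$ and $\ell_1,\dots,\ell_j$, and it has at most $2^{j-1}N^2$ points. The total number of virtual points is at most $2^NN^2\le8^N$.

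From now on, fix $i$ with $0\le i\le N-k$ and take $M=k+i$. Write $\Pi_j=L_1\cdots L_j$ and $G_j=K_j/\Pi_j$, with $\Pi_0=1$. By \eqref{eq:far}, $\Pi_k(b)\ne0$. The bump is
\[
g_i(t)=(-1)^k\,\frac{i!}{M!}\,G_k(t,b).
\]
It is a real polynomial of degree at most $k+i$.

\paragraph{Invisibility.}
We claim that $\ell_h(K_j(\cdot,a))$ vanishes identically in $a$ whenever $h\le j$. An evaluation commutes with $\partial_a$ and with multiplication by polynomials in $a$. So if $\ell_h$ annihilates $K_{j-1}$, then by \eqref{eq:darboux} it annihilates $K_j$. By induction this covers $h<j$. It also covers $h=j$ when $\ell_j$ annihilates $K_{j-1}$. In the remaining case,
\[
\ell_j(K_j)=L_jL_j'-L_j'L_j=0.
\]
This proves \ref{BP1}.

\paragraph{Behavior at the center.}
For $m\ge1$ and any polynomial $Q(t,a)$,
\[
\partial_a\big[(t-a)^mQ\big]=(t-a)^{m-1}\big[-mQ+(t-a)\,\partial_aQ\big].
\]
Induction on $j$ therefore gives $K_j=(t-a)^{M-j}Q_j(t,a)$, where $Q_j$ is a polynomial and
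\[
Q_j(a,a)=(-1)^j\frac{M!}{(M-j)!}\,\Pi_j(a).
\]
Taking $j=k$ and $a=b$ proves \ref{BP2}.

\paragraph{Size.}
Substituting $K_{j-1}=\Pi_{j-1}G_{j-1}$ into \eqref{eq:darboux} gives
\begin{equation}\label{eq:Grec}
G_j=\partial_aG_{j-1}+\Big(\sum_{h<j}\frac{L_h'}{L_h}-\frac{L_j'}{L_j}\Big)G_{j-1}.
\end{equation}
Put $\delta_0=1$. Let $D_j\subset\C$ be the closed disk with center $b$ and radius $2^{-j}\delta_j$. For $a\in D_j$ and $1\le h\le j$, every root of $L_h$ is at distance at least $\delta_h-\delta_j/2\ge\delta_j/2$ from $a$. In particular, $G_j$ is holomorphic in $a$ near $D_j$. Define
\[
S_j=\max\big\{|G_j(t,a)|:\ |t|\le R,\ a\in D_j\big\}.
\]
Since $|a|\le2$ on $D_0$, we have $S_0\le(R+2)^N$.

Now let $j\ge1$ and $a\in D_j$. The radius of $D_{j-1}$ is at least twice that of $D_j$. Cauchy's inequality gives $|\partial_aG_{j-1}(t,a)|\le2^jS_{j-1}/\delta_j$. The polynomials $L_1,\dots,L_j$ have at most $2^jM$ roots in total, counted with multiplicity. Each root contributes at most $2/\delta_j$ to the modulus of the bracket in \eqref{eq:Grec}. Therefore
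\[
S_j\le\frac{2^j(1+2M)}{\delta_j}\,S_{j-1}\le\frac{8^N}{\delta_j}\,S_{j-1}.
\]
Multiplying these bounds for $j=1,\dots,k$ and using $i!\le M!$ proves \ref{BP3}. \qed

\paragraph{Example.}
Take Jarratt's queries $f(0)$, $f'(0)$ and $f'(y)$, with $y\neq 0$, and let $M=3$. The construction gives
\begin{gather*}
L_1=-a^3,\qquad K_1=3a^2\,t(t-a)^2,\qquad L_2=3a^4,\\
K_2=-18a^5\,t^2(t-a),\qquad L_3=-18a^5y\,(3y-2a).
\end{gather*}
The nonzero root of $L_3$ is $\frac32y$. This is the point $w$ from the introduction.

\subsection{Proof of Lemma~\ref{lem:move}}

Let $d=|b-a|\le1/B\le1$. For $i<\mu$, the function $f^{(i)}$ vanishes to order $\mu-i$ at $a$. Since $|f^{(\mu)}|\le2\mu!$ on $[-1,1]$, Taylor's theorem gives
\[
|f^{(i)}(b)|/i!\le2\tbinom{\mu}{i}d^{\mu-i}\le2^{\mu+1}d^{\mu-i}.
\]
Take the bumps $g_0,\dots,g_{\mu-1}$ of Lemma~\ref{lem:bump}. Set $H=\sum_{i<\mu}\beta_ig_i$, where
\[
\beta_i=-\frac{f^{(i)}(b)}{i!}-\sum_{j<i}\beta_j\,\frac{g_j^{(i)}(b)}{i!}.
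\]
By \ref{BP1}, the evaluations $\ell_1,\dots,\ell_k$ annihilate $H$. By \ref{BP2}, $f+H$ vanishes to order at least $\mu$ at $b$.

By \eqref{eq:cauchy} and \ref{BP3}, $|g_j^{(i)}(b)|/i!\le B$. We claim that $|\beta_i|\le2^{\mu+1+i}d^{\mu-i}$. Indeed, by induction and $Bd\le1$,
\[
|\beta_i|\le2^{\mu+1}d^{\mu-i}+\sum_{j<i}2^{\mu+1+j}d^{\mu-j-1}\le2^{\mu+1+i}d^{\mu-i}.
\]
Hence $\|H\|_R\le B\sum_{i<\mu}|\beta_i|\le2^{2\mu+1}Bd\le8^\mu Bd$. \qed

\section{Incorporating memory: proof of Theorem~\ref{thm:memory}}

Arrange the given methods in a sequence in which each appears infinitely often. We run the construction preceding Lemma~\ref{lem:limit}, with $\eps_j=1$ at every stage.

At stage $j$, take the $j$th method in the sequence and stop it after $s$ rounds, with output $y_s$. The result is a method without memory that ignores $x$. Its schedule is $(q,\dots,q)$, so $n=qs$ and $P(\kk)\le(q+1)^s$. It may repeat evaluations from earlier stages, which Lemma~\ref{lem:key} allows. The constant $c_j$ does not depend on $s$. We can therefore choose $s\ge j$ so large that
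\[
\tfrac12\Delta_j\ge\tfrac12\exp\big(-q^2s^2(q+1)^s\log(1/c_j)\big)\ge\exp\big(-s^3(q+1)^s\big).
\]
By Lemma~\ref{lem:limit}, the limit function satisfies $|y_s-\alpha|\ge\exp(-s^3(q+1)^s)$ for this method and this $s$. Each method is treated at infinitely many stages, so the bound holds for infinitely many $s$. \qed

\section{Randomized methods: proof of Theorem~\ref{thm:random}}

We prove the bound for any schedule $\kk$, with $P=P(\kk)$ in place of $2^{n-1}$. Here measurable means that the output, and the restriction of each evaluation to polynomials of degree at most $n$, are Borel functions of the random seed, of $x$ and of the earlier answers. By conditioning on the seed, we may assume that the method is deterministic.

Every $f\in\calB$ satisfies $\frac34\le f'\le\frac54$ on $[-1,1]$ and has its zero in $[-\frac14,\frac14]$. Use the horizon $N=n$, and let $Y_1,\dots,Y_{s+1}$ be as in the proof of Lemma~\ref{lem:key}. With $\tau$ as in the theorem, put
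\[
\rho_1=\tau\eps,\qquad\rho_i=\tau\prod_{h=1}^{i-1}\rho_h^{k_h}\quad(2\le i\le s+1).
\]
Then $\rho_{i+1}\le\rho_i/2$, and \eqref{eq:final} holds for the same reason as before.

\paragraph{Passing to a Gaussian measure.}
For $x\in[-\frac12,\frac12]$, let
\[
A_x=\big\{f\in\calB:\ |\alpha(f)-x|\le\eps,\ \ |\varphi_f(x)-\alpha(f)|<\rho_{s+1}\big\}.
\]
By Fubini's theorem, the probability in the statement is at most
\[
\frac1{2\eps\,\mathrm{vol}(\calB)}\int_{-1/2}^{1/2}\mathrm{vol}(A_x)\,dx,
\]
where volume is measured in the monomial coefficients. It suffices to show that $\mathrm{vol}(A_x)\le C\eps\tau$, with $C$ depending only on $n$.

Fix $x$, and give a polynomial $f$ of degree at most $n$ the coordinates
\[
\xi(f)=\big(f(x)/\eps,\ f'(x),\ \dots,\ f^{(n)}(x)/n!\big)\in\R^{n+1}.
\]
This linear map has determinant $1/\eps$, and it sends $A_x$ into the cube $[-\frac54,\frac54]^{n+1}$. Let $\mathbb G$ be the measure under which $\xi(f)$ is a standard Gaussian vector. Its density is bounded below on the cube, so $\mathrm{vol}(A_x)\le C\eps\,\mathbb G(A_x)$. It remains to show that $\mathbb G(A_x)\le C\tau$.

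\paragraph{The first round that comes close.}
Let $X_i$ be the set of real parts $z$ of points of $Y_i$ that satisfy
\[
|z|\le1,\qquad|z-x|\le2\eps,\qquad\dist(z,Y_h)\ge\rho_h\ \text{ for all }h<i.
\]
This set has at most $8^n$ elements, and it is determined by the answers from rounds before $i$.

Let $f\in A_x$, and let $i$ be the first index with $\dist(\alpha,Y_i)<2\rho_i$. Such an index exists, because $i=s+1$ qualifies. Let $z$ be the real part of a point of $Y_i$ nearest to $\alpha$. Then $|z-\alpha|<2\rho_i\le\eps$. For $h<i$, we have $\dist(z,Y_h)\ge2\rho_h-2\rho_i\ge\rho_h$. Thus $z\in X_i$ and $|f(z)|\le3\rho_i$. We conclude that
\begin{equation}\label{eq:union}
\mathbb G(A_x)\le\sum_{i=1}^{s+1}\mathbb G\big(\,|f(z)|\le3\rho_i\text{ for some }z\in X_i\big).
\end{equation}

\paragraph{Bumps give conditional variance.}
Condition on the answers from rounds before $i$. The conditional law of $\xi(f)$ is Gaussian, and its covariance is the orthogonal projector onto the common kernel of the evaluations made so far. This follows by conditioning one round at a time, since the evaluations of a round are fixed once the earlier answers are known.

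Let $z\in X_i$. If a polynomial $g$ of degree at most $n$ lies in that kernel and $g(z)=1$, then by the Cauchy--Schwarz inequality $f(z)$ has conditional standard deviation at least $1/\|\xi(g)\|$, where the norm is Euclidean. We find such a $g$ in two cases.

\emph{Case 1: $i=1$.} Take $g=1$. Then $\|\xi(g)\|=1/\eps=\tau/\rho_1$.

\emph{Case 2: $i\ge2$.} Take the bump $g_0$ of Lemma~\ref{lem:bump} at $b=z$, with $\delta_j=\rho_h$ for the evaluations of round $h$. It satisfies
\[
\|g\|_2\le B:=\Gamma(n,2)\prod_{h<i}\rho_h^{-k_h}=\Gamma(n,2)\,\tau/\rho_i.
\]
By \eqref{eq:cauchy}, the last $n$ coordinates of $\xi(g)$ are at most $B$ in absolute value. For the first coordinate, $B\ge1/\rho_1\ge1/\eps$ gives $|g(x)|\le1+2\eps B\le3\eps B$. Hence $\|\xi(g)\|\le(n+3)B$.

In both cases, the conditional standard deviation of $f(z)$ is at least
\[
\sigma_i=\frac{\rho_i}{(n+3)\,\Gamma(n,2)\,\tau}.
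\]
So $|f(z)|\le3\rho_i$ has conditional probability at most $3\rho_i/\sigma_i$. Summing over $z\in X_i$ and over $i$ in \eqref{eq:union} gives
\[
\mathbb G(A_x)\le3(n+1)(n+3)\,8^n\,\Gamma(n,2)\,\tau.
\]
This proves the theorem. \qed

\medskip
In particular, no measurable randomized method can have error $o(|x-\alpha|^{P})$ in probability, as $x\to\alpha$, for every $f\in\calB$. Otherwise, by dominated convergence, the probability in the theorem would tend to $1$ as $\eps\to0$, for each fixed $\tau$.

\section{Matching methods, and deriving Corollary~\ref{cor:variants}}\label{app:match}

\subsection{The order $P(\kk)$ is attained}

We recall the classical construction by inverse Hermite interpolation \citep{Tra64,KT74,Woz76}. Let $u$ be analytic with a simple zero at $\alpha$, and let $v$ be its local inverse, so that $v(0)=\alpha$. For $f\in\calF_\mu$, take $u=f^{(\mu-1)}$.

Assume first that $k_1\ge2$, and set $z_1=x$. In round $i$, evaluate $u,u',\dots,u^{(k_i-1)}$ at $z_i$. These values determine $v,v',\dots,v^{(k_i-1)}$ at $w_i=u(z_i)$. If $w_i=0$, return $z_i$. Otherwise, let $z_{i+1}$ be the value at $0$ of the Hermite interpolant of $v$ at $w_1,\dots,w_i$, with multiplicities $k_1,\dots,k_i$. The output is $z_{s+1}$.

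For $x$ near $\alpha$, the remainder formula for Hermite interpolation gives
\[
|z_{i+1}-\alpha|\le C\prod_{h\le i}|w_h|^{k_h}.
\]
Since $|w_h|$ is comparable to $|z_h-\alpha|$, this implies $|w_{i+1}|<|w_i|$, so the nodes are distinct. It also implies $z_i-\alpha=O(|x-\alpha|^{p_i})$, where $p_1=1$ and $p_{i+1}=\sum_{h\le i}k_hp_h$. Thus $p_2=k_1$, and $p_{i+1}=(k_i+1)p_i$ for $i\ge2$. Therefore $p_{s+1}=P(\kk)$.

If $k_1=1$ and $s\ge2$, use the first two rounds to evaluate $u,\dots,u^{(k_2)}$ at $x$. This simulates the schedule $(k_2+1,k_3,\dots,k_s)$, which has the same value of $P$. If $k_1=s=1$, return $x$.

\subsection{Proof of Corollary~\ref{cor:variants}}

(a) For $f\in\calF_{m+1}$, the point $\alpha$ is a simple zero of $f^{(m)}$. Theorem~\ref{thm:main} with $\mu=m+1$ therefore bounds the order by $2^{n-1}$. The method above, with $u=f^{(m)}$ and $\kk=(1,\dots,1)$, attains this bound.

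(b) For $f\in\calF_1$, let $F(z)=(f(z_1),z_2,\dots,z_d)$. This map has a nonsingular zero at $(\alpha,0,\dots,0)$. For every $j\ge0$, the derivative $D^jF(z)$ can be computed from $z$ and the single number $f^{(j)}(z_1)$. Run the given method on $F$ from $(x,0,\dots,0)$, and return the first coordinate of its output. This is a scalar method without memory, with $n$ evaluations, whose order is at least that of the given method. By Theorem~\ref{thm:main}, that order is at most $2^{n-1}$. \qed

\end{document}
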